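# Unitary Brownian Motion, SLE₄ and CLE₄

Claude

*Autonomous unpublished manuscript*

**Abstract.** The eigenvalue trajectories of two unitary Brownian motions, when superimposed, decompose into disjoint simple curves. These are the level lines of the argument of the ratio of the two characteristic polynomials. We prove that if both motions start from the same Haar-distributed matrix, then the outermost loops converge, as curves, to the conformal loop ensemble CLE₄. If one eigenvalue of one starting matrix is moved, the resulting open curve converges to chordal SLE₄. In both cases the convergence holds jointly with that of the underlying field, and the limits are the level lines of the limiting Gaussian free field.

## 1 Context and Statement of Results

Hughes, Keating and O'Connell [HKO] identified the logarithm of the characteristic polynomial of a large random unitary matrix as a log-correlated field. Much of the finer structure of this field has since been recovered from the matrices: its multiplicative chaos [We, F], its moments of moments [F, AN], and its maximum [PZ, LNPZ].

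For unitary Brownian motion the limit is the two-dimensional Gaussian free field (GFF). This goes back to Spohn [Sp]. Forkel and Sauzedde found the optimal Sobolev spaces for the convergence [F, Chapter 5], and Bourgade and Falconet [BF] obtained the Liouville measure. The planar GFF also has level lines, which are SLE₄ curves [SS1, SS2]. In this paper we show that they are the scaling limits of curves drawn by the eigenvalues themselves.

Let $(U_t)_{t\ge0}$ be Brownian motion on $U(N)$, normalised as in [F]. Lift its eigenangles to continuous functions with $x_j<x_{j+1}$ and $x_{j+N}=x_j+2\pi$. They satisfy
$$dx_j=b_j(x)\,dt+\sqrt{2/N}\,dB_j,\qquad b_j(x)=\frac1N\sum_{1\le k\le N,\ k\ne j}\cot\frac{x_j-x_k}{2}.\tag{1.1}$$
Let $U_0$ be Haar-distributed, with $x_0(0)<0\le x_1(0)$. Let $(V_t)$ be a second such motion, driven by independent noise, with eigenangles $y_j$. We consider two starting points.

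* **Case A.** $V_0=U_0$ and $y(0)=x(0)$. By reversibility, $U$ and $V$ are then the future and the past of one stationary motion.
* **Case B.** We fix an arc $I=[a,b]$, and obtain $V_0$ from $U_0$ by moving its first eigenvalue in $I$ to $e^{ib}$. The labels are chosen so that $x_j(0)\le y_j(0)\le x_{j+1}(0)$. We ignore the event, of vanishing probability, that $I$ contains no eigenvalue.

We identify the cylinder $\mathcal C=(0,\infty)\times\mathbb R/2\pi\mathbb Z$ with $\mathbb D\setminus\{0\}$ through $z=e^{-t+i\theta}$, and set
$$H_N(t,\theta)=\sum_{j\in\mathbb Z}\big(1_{x_j(t)\le\theta}-1_{y_j(t)\le\theta}\big),\qquad\phi_N=\pi H_N .$$
With $p_U(t,\theta)=\det(1-e^{-i\theta}U_t)$ and the branch of the logarithm used in [F],
$$\phi_N=\Im\log p_U-\Im\log p_V-\tfrac12\textstyle\sum_{j=1}^N(x_j-y_j).$$

Trajectories of the same matrix never meet, but those of $U$ meet those of $V$. An *arc* is a maximal piece of a trajectory without meetings. We join two arcs if they end at the same point, or begin at the same point. The resulting curves are the *level lines*, and they are simple and disjoint (Lemma 7). A line has *height* $k+\frac12$ if $H_N$ equals $k$ and $k+1$ on its two sides.

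All level lines are loops, except that in Case B there is one open line $\gamma_N$. It joins the old and new positions of the moved eigenvalue. The *sign* of a loop is $+$ if the larger value of $H_N$ is on its inner side, and $-$ otherwise. A loop has *generation* $k$ if it is surrounded by exactly $k-1$ others.

Let $h$ be the zero-boundary GFF in $\mathbb D$, with covariance $\log|(1-z\bar w)/(z-w)|$. In this normalisation the Schramm–Sheffield height gap $2\lambda$ equals $\pi$. Let $\omega_I$ be the harmonic measure of $I$. Put $\phi=h$ in Case A and $\phi=h+\pi\omega_I$ in Case B. The level lines of $\phi$ are characterised as follows.

**Theorem 1** (Schramm, Sheffield [SS2]; Miller, Sheffield, see [ASW]; Aru, Sepúlveda, Werner [ASW]; Aru, Lupu, Sepúlveda [ALS1]). *There is a pair $(A,m)$, coupled with $h$, with the following properties.*

* *$A\supset\partial\mathbb D$ is a compact connected subset of $\overline{\mathbb D}$ of zero area.*
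* *$m$ is constant on each component of $\mathbb D\setminus A$, with values $\pm\pi$ in Case A and values in $\{0,\pi\}$ in Case B.*
* *Given $(A,m)$, the field $\phi-m$ is a zero-boundary GFF in $\mathbb D\setminus A$.*

*Any such pair is almost surely equal to one and the same measurable function of $h$. In Case A the components of $\mathbb D\setminus A$ are bounded by the loops of a CLE₄, whose signs we define to be those of $m$. In Case B, $A=\partial\mathbb D\cup\eta$, where $\eta$ is a chordal SLE₄ between the ends of $I$, and $m=\pi$ exactly on the side adjacent to $I$.*

We call the side adjacent to $I$ the *positive side*. Curves are compared in the uniform distance, up to reparametrisation, associated with
$$d_*(z,w)=\min\{|z-w|,\ 2-|z|-|w|\}.$$
This is the Euclidean distance with $\partial\mathbb D$ collapsed to a point.

In our two main results, the eigenvalue processes for all $N$ are realised on one probability space with $h$, in such a way that $\phi_N\to\phi$ in probability as distributions on $\mathcal C$. In particular, the convergences hold jointly in law.

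**Theorem 2.** *In Case B, the curve $\gamma_N$ converges in probability to the SLE₄ curve $\eta$.*

**Theorem 3.** *In Case A, the outermost loops converge in probability to the CLE₄ loops of $h$. That is, for every $\varepsilon>0$, with probability tending to one there is a sign-preserving partial matching of the two families such that matched loops are within distance $\varepsilon$ as curves, and unmatched loops have $d_*$-diameter at most $\varepsilon$.*

*Moreover, for each $k$, the complement in $\overline{\mathbb D}$ of the interiors of the loops of generation $k$ converges in probability, in the Hausdorff distance, to the corresponding set for the nested CLE₄ of $h$.*

**Remark 4.** The curves are not smoothed, and there is no parameter to tune. The jump $\pi$ of $\Im\log p_U$ at an eigenvalue is exactly the height gap of the limiting field. We are not aware of an earlier SLE or CLE scaling limit for eigenvalues of random matrices.

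**Remark 5.** The closest earlier results concern lattice models. Convergence of level lines to SLE₄ was proved by Schramm and Sheffield [SS1] for the discrete GFF, and by Miller [Mi] for uniformly convex gradient models. Our loops are a continuous analogue of double-dimer loops. For those, Kenyon [K], Dubédat [Du], and Basok and Chelkak [BC] studied topological observables and matched their limits with CLE₄. Folding one dimer configuration onto itself is studied in [LRR]. We do not use these results.

**Remark 6.** Because we use $d_*$, the theorems say nothing about portions of curves that stay within distance $o(1)$ of $\partial\mathbb D$. For generations $k\ge2$ we prove only the Hausdorff convergence stated.

## 2 Proof Strategy and Outline

Pairings $\langle\cdot,\cdot\rangle$, Laplacians and convolutions refer to the flat metric on $\mathcal C$.

Let $\xi,\xi'$ be independent white noises on $\mathcal C$, independent of the starting matrices, and let $J_j=[2\pi(j-1)/N,2\pi j/N)$. We drive $x_j$ by $B_j(t)=\sqrt{N/2\pi}\,\xi((0,t]\times J_j)$, and $y_j$ in the same way by $\xi'$.

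Let $\Lambda$ multiply the $k$-th Fourier coefficient in $\theta$ by $|k|$. For $\rho\in C_c^\infty(\mathcal C)$ set
$$g_\rho(t)=\int_t^\infty e^{-(s-t)\Lambda}\rho(s)\,ds,\qquad\langle h,\rho\rangle=\sqrt\pi\,(\xi'-\xi)(g_\rho).\tag{2.1}$$
A calculation in each Fourier mode shows that $h$ has covariance $2\pi(-\Delta)^{-1}$ with Dirichlet condition at $t=0$. It is therefore the GFF above.

For a random variable $Z$, let $Z^f$ be obtained by replacing $\xi'$ with $\xi'+\pi^{-1/2}u$, where $u=(\partial_t+\Lambda)f$. Here $f$ is a sum of a function in $C_c^\infty(\mathcal C)$ and a Lipschitz function of $t$ which vanishes at $0$ and is eventually constant. Then $h^f=h+f$. The equation for $y_j$ acquires the drift $2u_j/N$, where $u_j(t)$ is the mean of $u(t,\cdot)$ on $J_j$. If $f$ depends only on $t$, then exactly
$$y_j^f=y_j+2f(t)/N.\tag{2.2}$$

By the Cameron–Martin theorem, such shifts preserve null sets and convergence in probability. Also, for fixed $Z$,
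$$Z^f\to Z\ \text{ in probability as }\ \|\nabla f\|_2\to0.\tag{2.3}$$

In Case B let $A_N=\partial\mathbb D\cup\gamma_N$, and let $m_N$ be $\pi$ times the indicator of the positive side of $\gamma_N$. In Case A fix $k\ge1$. Let $A_N$ be the complement in $\overline{\mathbb D}$ of the interiors of the loops of generation $k$, and let $m_N=\pi\sum\operatorname{sign}(L)1_{\operatorname{int}L}$, summed over the loops of generation at most $k$.

The proof rests on four lemmas.

**Lemma 7.** *Almost surely:*

*(a) The level lines are disjoint simple curves, and all except $\gamma_N$ are loops. Off the trajectories, $H_N=\sum_L\operatorname{sign}(L)1_{\operatorname{int}L}$, plus the indicator of the positive side in Case B.*

*(b) A line of height $k+\frac12$ lies in the closure of a connected open set on which $H_N\ge k+1$, and in the closure of one on which $H_N\le k$.*

*(c) Given the level lines as curves, the signs of the loops are independent and uniform.*

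**Lemma 8.** *(a) Let $\mathcal R_T$ be the event that $x_j(t)$ and $y_j(t)$ are within $N^{-4/5}$ of $2\pi j/N$ for all $j$ and all $t\le T$. Then $\mathbb P(\mathcal R_T)\to1$.*

*(b) For some $r$, $\phi_N\to\phi$ in probability in $H^{-r}_{\rm loc}(\mathcal C)$.*

*(c) For $f\in C_c^\infty(\mathcal C)$ we have $\frac N2|y_j^f(t)-y_j(t)|\le t\|u\|_\infty$, and*
$$\sup_{j,t}\Big|\tfrac N2\big(y_j^f(t)-y_j(t)\big)-f(t,2\pi j/N)\Big|\to0\quad\text{in probability.}$$

**Lemma 9.** *Let $B$ be an open rectangle of width less than $2\pi$ with compact closure in $\mathcal C$, and let $f\in C_c^\infty(B)$. Let $Y_N$ be uniformly bounded and determined by the trajectories outside $B$. Then $\operatorname{Cov}(Y_N,\Phi(\langle\phi_N,\Delta f\rangle))\to0$ for every bounded Lipschitz $\Phi$.*

Write $\|\rho\|_\delta$ for the $L^{8/3}(\mathcal C)$ norm of $z\mapsto\sup_{B(z,\delta)}|\rho|$.

**Lemma 10.** *For $\varepsilon>0$ and $\ell\ge1$ there is $C$ with the following property. Let $\delta\in(0,1]$ and $T\ge0$. Let $\rho_N$ be a test function determined by $A_N$, supported in $\{T\le t\le T+\ell\}$ and within distance $5\delta$ of $A_N$ in the cylinder. Then*
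$$\limsup_{N\to\infty}\mathbb P\big(|\langle\phi_N-m_N,\rho_N\rangle|>C\delta\|\rho_N\|_\delta\big)\le\varepsilon.$$

Lemma 9 says that the field away from $A_N$ is asymptotically a GFF plus a harmonic function. Lemma 10, the main estimate, identifies that function. It rules out, for instance, a second line running alongside the first at a vanishing distance. The difficulty is that the path measure is uniformly log-concave only in the time direction, since neighbouring trajectories interact through a hard constraint.

In Section 3 we deduce Hausdorff convergence. Identifying a limit through the uniqueness of a local set follows [SS2, ALS2]. In Section 4 we pass to convergence of curves, using $\gamma_N$ as a barrier together with the exact shifts (2.2). The four lemmas are proven in Sections 5 to 7.

## 3 Convergence in the Hausdorff Distance

**Proposition 11.** *The pair $(A_N,m_N)$ converges in probability to the pair in Theorem 1, or in Case A to its $k$-th nested version. The topology is the Hausdorff topology for $A_N$ and the weak-$*$ topology of $L^\infty$ for $m_N$.*

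**Proof.** Let $(\phi,A,m)$ be a subsequential limit in law. In Case A we take the limit jointly with the earlier generations. Let $\mathcal G$ be generated by $(A,m)$ and these earlier limits. The set $A$ is connected and contains $\partial\mathbb D$, and $m$ is constant on each component of $\mathbb D\setminus A$, with the prescribed possible values.

*Step 1: the field away from $A$.* Let $B$ be as in Lemma 9. The event $A_N\cap\bar B=\emptyset$ is determined by the trajectories outside $B$. On that event, so are $(A_N,m_N)$ and the earlier generations.

Let $Y$ be bounded, $\mathcal G$-measurable, and zero unless $A\cap\bar B=\emptyset$. By Lemma 9, applied first to continuous $Y$, the family $\langle h,\Delta f\rangle$, $f\in C_c^\infty(B)$, is independent of $(Y,h|_{\mathcal C\setminus\bar B})$. By the Markov property, this family and $h|_{\mathcal C\setminus\bar B}$ generate $h$. Hence $\mathbb E(Y\mid h)$ is unchanged by $h\mapsto h+f$ for $f\in C_c^\infty(B)$. A partition of unity now gives, for every $f\in C_c^\infty(\mathcal C)$:
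$$\text{if }Y=0\text{ unless }A\cap\operatorname{supp}f=\emptyset,\text{ then }\mathbb E(Y\mid h)\text{ is invariant under }h\mapsto h+f.\tag{3.1}$$

By the Cameron–Martin formula, conditionally on $\mathcal G$,
$$\langle\phi,\Delta f\rangle\sim\mathcal N\big(0,2\pi\|\nabla f\|_2^2\big)\qquad\text{whenever }A\cap\operatorname{supp}f=\emptyset.\tag{3.2}$$
By density, and since the origin has zero capacity, this holds for $\mathcal G$-measurable $f\in C_c^\infty(\mathbb D\setminus A)$.

*Step 2: $0\notin A$ almost surely.* Let $\rho^T$ be a fixed smooth probability density depending only on $t$, translated to $[T,T+1]$. Apply Lemma 10 with $\delta=\ell=1$ and $\rho_N=\rho^T1\{A_N\text{ reaches time }T\}$. Since $m$ is bounded,
$$\mathbb P(0\in A)\le\varepsilon+\mathbb P(|\langle\phi,\rho^T\rangle|\le C_\varepsilon).$$
The last variable is Gaussian with variance $T+O(1)$. Let $T\to\infty$ and then $\varepsilon\to0$.

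*Step 3: the conditional law of $\phi-m$.* Fix $\rho\in C_c^\infty(\mathcal C)$ and a radial mollifier $\chi_\delta$ of radius $\delta$. Let $D_\delta$ be the set of points at cylinder distance more than $2\delta$ from $A$, together with the origin. Let $\mu_\delta$ be the exit distribution from $D_\delta$ of Brownian motion started from $\rho$. Mass starting outside $D_\delta$ stays where it is. With $G_D$ the Green function of $D$, put
$$\rho_\delta=\mu_\delta*\chi_\delta,\qquad f_\delta=(G_{D_\delta}\rho)*\chi_\delta .$$
Then $f_\delta\in C_c^\infty(\mathbb D\setminus A)$ and $-\Delta f_\delta=2\pi(\rho*\chi_\delta-\rho_\delta)$. As $m$ is locally constant off $A$,
$$\langle\phi-m,\rho*\chi_\delta\rangle=-\tfrac1{2\pi}\langle\phi,\Delta f_\delta\rangle+\langle\phi-m,\rho_\delta\rangle.\tag{3.3}$$
By (3.2), the first term on the right is conditionally Gaussian. Its variance tends to $\langle\rho,G_{\mathbb D\setminus A}\rho\rangle$, because $f_\delta\to G_{\mathbb D\setminus A}\rho$ in Dirichlet norm.

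Since $A$ is connected, Beurling's estimate gives $|\mu_\delta|(Q)\le C\delta^{1/2}$ for every square $Q$ of side $\delta$. The total mass is bounded. Hence $\|\rho_\delta\|_\infty\le C\delta^{-3/2}$ and
$$\delta\|\rho_\delta\|_\delta\le C\delta\cdot\delta^{-\frac32\cdot\frac58}=C\delta^{1/16}.$$

The measure $\mu_\delta$ depends continuously on $A$. Indeed, Brownian motion that hits the closed $2\delta$-neighbourhood of $A$ enters the open one immediately. We may therefore apply Lemma 10 to the same function of $A_N$, on the event $A_N\subset\{t<\ell-1\}$, and pass to the limit with Lemma 8(b). By Step 2 this event has probability close to one for large $\ell$.

It follows that the last term in (3.3) tends to zero in probability as $\delta\to0$. So, given $\mathcal G$, $\phi-m$ is a zero-boundary GFF in $\mathbb D\setminus A$.

*Step 4: identification.* The variance of $\phi*\chi_\delta(z)$ is $\log(1/\delta)+O(1)$. Its conditional mean given $\mathcal G$ is bounded. Its conditional variance is always at most $\log(1/\delta)+O(1)$, and it is $O(1)$ if $z\in A$, because $A$ is connected. Hence $\mathbb P(z\in A)=0$, and $A$ has zero area.

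Theorem 1 now identifies $(A,m)$. For $k\ge2$ we apply it inductively, inside each loop of generation $k-1$. The limit is a function of $h$, and $\phi_N\to\phi$ in probability, so the convergence holds in probability. ∎

## 4 Proof of Theorems 2 and 3

### 4.1 Two properties of the free field

We use the following results on the GFF on the metric graph of a lattice approximation of $\mathbb D$, as the mesh tends to zero.

**Theorem 12** (Lupu [Lu]; Aru, Lupu, Sepúlveda [ALS2, ALS3]).

*(a) For zero boundary values, the sign clusters ordered by diameter converge in the Hausdorff distance, jointly with their signs and the field. The limits, called the clusters of $h$, are measurable functions of $h$. They are disjoint compact connected subsets of $\mathbb D$, with diameters tending to zero, and their outer boundaries are simple loops. The outer boundaries and signs of the outermost clusters are the signed loops of Theorem 1.*

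*(b) For boundary values $\pi1_I$, the union of the boundary and the positive clusters attached to it converges in the Hausdorff distance, jointly with the field, to a measurable function of the field which contains $\eta$.*

A *filled cluster* is the closed Jordan domain bounded by the outer boundary of a cluster.

**Lemma 13.** *For $i=1,2$, let $\Omega_i\subset\mathbb D$ be a random Jordan domain and $g_i$ a random continuous function on $\mathbb D$. Suppose that, given $(\Omega_i,g_i)$, the restriction of $h-g_i$ to $\Omega_i$ is a zero-boundary GFF. Then almost surely the following holds. If a disc $B\subset\mathbb D$ meets $\partial\Omega_1$ and $\Omega_1\cap B=\Omega_2\cap B$, then $g_1=g_2$ somewhere on $\partial\Omega_1\cap B$.*

**Proof.** We may take $B$ rational. Let $q$ be a rational point of $\Omega_1\cap B$. Its component in $\Omega_1\cap B$ is a Jordan domain. Let $\psi$ map $\mathbb D$ conformally onto it, with $\psi(0)=q$ and $\psi'(0)>0$. Let $J\subset\partial\mathbb D$ be a closed rational arc with $\psi(J)\subset B$. Let $\nu_n$ be the uniform probability measure on $\{r\zeta:\zeta\in J,\ 2^{-n}<1-r<2^{1-n}\}$.

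The function $G_{\Omega_1}(\psi(v),\psi(v'))-G_{\mathbb D}(v,v')$ is harmonic in each variable and vanishes on $\partial\mathbb D$ near $J$. So $\int(h-g_1)\circ\psi\,d\nu_n$ has conditional variance $O(2^{-n})$. Hence $\int h\circ\psi\,d\nu_n$ converges to the mean of $g_1\circ\psi$ on $J$, almost surely for all the countably many choices of $B,q,J$. The same is true for $\Omega_2$ and $g_2$. If $\Omega_1\cap B=\Omega_2\cap B$, the two sequences coincide, and so do the two means. ∎

From now on we drive Case A, and Case B for all rational arcs, by the same noises. Where the two cases occur together, a superscript $I$ marks Case B. Solutions of (1.1) with the same noise stay ordered, so
$$H_N\le H_N^I\le H_N+1.\tag{4.1}$$

Let $0\le f\in C_c^\infty(\mathcal C)$ and put $f_\varepsilon(t)=\min(t\|u\|_\infty,\varepsilon)$. Then $\|\nabla f_\varepsilon\|_2\to0$ as $\varepsilon\to0$. By Lemma 8(c) and (2.2), with probability tending to one,
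$$H_N^I\le H_N^{I,f+f_\varepsilon}\quad\text{everywhere.}\tag{4.2}$$
By Lemma 7(b), Proposition 11 and (2.3), the positive side of $\eta^{I,f}$ is therefore increasing in $f$.

**Lemma 14.** *There is a countable set of nonnegative $f\in C_c^\infty(\mathcal C)$ with the following property, almost surely. Let $p\ne q$ be points of $\mathbb D$ that do not lie in a common filled positive cluster of $h$. Then for some rational $I$ and some $f$ in the set, $p$ is on the positive side and $q$ on the negative side of $\eta^{I,f}$.*

**Proof.** Call $K$ a *corridor* if it is the intersection of $\overline{\mathbb D}$ with a finite union of rational open discs, meets $\partial\mathbb D$, and has $K\cap\mathbb D$ connected.

(i) Let $I\subset K$ be an arc and $B\subset K\cap\mathbb D$ a closed rational disc. We claim that almost surely $B$ is on the positive side of $\eta^{I,f}$ for some $f\ge0$ supported in $K$, taken from a fixed countable set.

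By the support theorem for SLE [TY], for some compact $K'\subset K$ the event
$$E=\{\eta^I\subset K',\ B\text{ is on its positive side}\}$$
has positive probability. Let $\mathcal F$ be a countable dense $\mathbb Q$-subspace of $C_c^\infty(K\cap\mathcal C)$. The event $\bigcup_{f\in\mathcal F}E^f$ is invariant under shifts by $\mathcal F$. By (3.1) it is also invariant under shifts by $C_c^\infty(\mathcal C\setminus K')$. Together these span a dense subspace of the Cameron–Martin space of $h$, so the event has probability one. By monotonicity we may replace each $f$ by a nonnegative majorant supported in $K$.

(ii) Fix a smooth function $\vartheta$ supported in $K$ and equal to one near a point of $\partial\mathbb D$. Let rational arcs $I_n$ shrink to that point, and put $g_n=(1-\vartheta)\pi\omega_{I_n}$. For large $n$, $g_n$ vanishes on $\partial\mathbb D$, and $\|\nabla g_n\|_2\to0$. If $f$ is supported in $K$, then $\pi\omega_{I_n}+f=g_n$ outside $K$. Consequently
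$$\eta^{I_n,f}\subset\bar K\cup\bigcup\{\text{positive clusters of }h+g_n\text{ that meet }\bar K\}.\tag{4.3}$$
Indeed, on the metric graph a positive path from $I_n$ is, after its last exit from $K$, also positive for the second field. This inclusion passes to the limit by Theorem 12. That theorem remains valid after the shifts by $f$ and $g_n$, because the discrete Cameron–Martin densities converge and are bounded in $L^2$.

By (2.3), we may thin out the sequence $I_n$ so that each cluster of $h+g_n$, with its sign, converges almost surely to that of $h$.

(iii) The maximal filled positive clusters are disjoint closed Jordan domains in $\mathbb D$ with diameters tending to zero. By Moore's theorem, collapsing each to a point yields a closed disc. In that disc $p$ and $q$ are distinct, so they can be joined to the boundary by disjoint arcs.

The preimages are disjoint continua $K_p$ and $K_q$, and no positive cluster meets both. The same then holds for $\bar K$ and $K_q$, where $K$ is a sufficiently thin corridor containing $K_p$. By (ii), for large $n$ the curve $\eta^{I_n,f}$ misses $K_q$ for every $f$ from (i). Thus $q$ is on its negative side. By (i), we can choose $f$ so that $p$ is on its positive side. ∎

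### 4.2 Excluding long thin loops

It suffices to prove the theorems along a subsequence of any given sequence. We choose one along which the countably many convergences used below hold almost surely.

**Lemma 15.** *In Case A, the following holds almost surely. Let $P$ be a subsequential Hausdorff limit of connected sets, each lying in the closure of a connected open set on which $H_N\ge1$. If $P\cap\mathbb D$ has more than one point, then $P$ lies in a filled positive cluster of $h$. The same holds with $H_N\le-1$ and negative clusters.*

**Proof.** Take $I$ and $f$ as in Lemma 14. By (4.1) and (4.2), the open sets do not meet $\gamma_N^{I,f+f_\varepsilon}$ for large $N$. By Proposition 11, $P$ does not meet both open sides of $\eta^{I,f+f_\varepsilon}$. Letting $\varepsilon\to0$ along a suitable sequence, the same is true of $\eta^{I,f}$.

By Lemma 14, $P\cap\mathbb D$ lies in one maximal filled positive cluster. That set is compact in $\mathbb D$ and $P$ is connected, so it contains $P$. The second statement follows by exchanging $x$ and $y$. ∎

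We now treat the two theorems together. Fix a rational $z\in\mathbb D\setminus\{0\}$.

* In Case A, let $\Gamma_N$ and $\Gamma$ be the outermost loops around $z$ of $H_N$ and $h$, with interiors $\Omega_N$ and $\Omega$.
* In Case B, let $\Gamma_N=\gamma_N$ and $\Gamma=\eta$, with positive sides $\Omega_N$ and $\Omega$. We work on the event $z\in\Omega$.

We claim that
$$\Gamma_N\to\Gamma\text{ in the }d_*\text{-Hausdorff distance},\qquad1_{\Omega_N}\to1_\Omega\text{ locally uniformly on }\mathbb D\setminus\Gamma.\tag{4.4}$$
In Case B this is Proposition 11. In Case A, that proposition shows that $\Omega_N$ eventually contains each compact subset of $\Omega$, and that $\Gamma_N$ has the sign of $\Gamma$. No limit of $\Gamma_N$ lies in $\partial\mathbb D$, since otherwise $A\cap\mathbb D$ would be empty. By Lemma 15, every limit lies in a filled cluster. This cluster contains $\Omega$, so it equals $\bar\Omega$, and (4.4) follows.

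Let $E_N(c,r)$ be the event that some loop outside $\bar\Omega_N$ has a subarc of $d_*$-diameter at least $c$ which lies within $d_*$-distance $r$ of $\Gamma_N$.

**Lemma 16.** *For each $c>0$, $\lim_{r\to0}\limsup_N\mathbb P(E_N(c,r))=0$.*

**Proof.** Otherwise $\mathbb P(E_N(c,r_N))$ is bounded below along a subsequence, for some $r_N\to0$. We use Lemma 7(c), losing a factor two in probability, to prescribe the sign of the height of the offending loop. In Case A we take it opposite to the sign of $\Gamma_N$, and in Case B we take it negative. With positive probability this happens for infinitely many $N$.

In Case A, Lemmas 7(b) and 15 then place an arc of $\Gamma$ in a filled cluster of the opposite sign. This is impossible, since the only filled cluster meeting $\Gamma$ is its own.

In Case B, the same lemmas and $H_N\le H_N^I$ place an arc of $\eta$ in a filled negative cluster of $h$. On the other hand, by Lemma 7(b) and (4.1), $\gamma_N$ lies in the closure of a connected open set where $H_N\ge0$, and of one where $H_N\le0$. So it does not enter the interior of any outermost loop of $H_N$, and $\eta$ does not enter any outermost loop of $h$.

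The arc therefore lies on a negative outermost loop $L$. Near an inner point of the arc, the interior of $L$ coincides with one side of $\eta$. Lemma 13 gives $-\pi\in\{-\pi\omega_I,\ \pi-\pi\omega_I\}$ at some point of $\mathbb D$. This is false, as $0<\omega_I<1$. ∎

### 4.3 Convergence of the curves

Let $\psi_N:\mathbb D\to\Omega_N$ and $\psi:\mathbb D\to\Omega$ be the conformal maps normalised at $z$. By (4.4) and the kernel theorem, $\psi_N\to\psi$ locally uniformly. The curves converge once the $\psi_N$ are $d_*$-equicontinuous on $\overline{\mathbb D}$ in probability.

By Wolff's length–area lemma [Po, Section 2.2], it suffices to prove the following. Let $c>0$ and $r_N\to0$. Let $F_N$ be the event that a crosscut of $\Omega_N$ of diameter at most $r_N$ separates from $z$ an arc of $\partial\Omega_N$ of $d_*$-diameter at least $c$. Then $\mathbb P(F_N)\to0$.

Suppose instead that $\mathbb P(F_N)\ge\alpha>0$ along a subsequence. In Case A we may include in $F_N$ that $\Gamma_N$ is positive, by symmetry.

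Every subarc of $\Gamma$ has dimension $3/2$ [Be, SW], so none lies in a circle $\{t=\text{const}\}$. We can therefore choose a smooth compactly supported function $f(t)\in[0,1]$, and finitely many time slabs, with the following property. With probability at least $1-\alpha/10$, every subarc of $\Gamma$ of $d_*$-diameter at least $c/10$ crosses a slab on which $f=0$ and a slab on which $f=1$. Let $c'>0$ be a lower bound for the $d_*$-diameter of a crossing of the middle third of any of these slabs.

Let a prime denote the shift by $-\varepsilon f$. Choose $r$ small using Lemma 16, and then $\varepsilon\in(0,1)$ small. The shift changes probabilities by $O(\varepsilon)$. Using also (2.3) and (4.4), we see that for large $N$ the following hold with probability at least $1-\alpha/10$:

* $E_N(c',r)$ fails for the primed system;
* $\Gamma_N$ is within distance $r$ of $\Gamma_N'$;
* in Case A, $\Gamma'_N$ has the same sign as $\Gamma_N$.

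With positive probability, then, all these events and $F_N$ occur for infinitely many $N$. Fix such an outcome. By (2.2), $H_N'\le H_N$, with equality at times when $f=0$. Lemma 7(b) gives $\Omega_N'\subset\Omega_N$.

Pass to a subsequence along which the crosscuts converge to a point $p$. Let $O_N\subset\Omega_N$ be the region they cut off. By (4.4), all limit points of $O_N$ lie in $\Gamma\cup\partial\mathbb D$.

The cut-off boundary arc has a subarc of diameter at least $c/8$, at distance at least $c/5$ from $p$. Its limit crosses a slab where $f=0$. So it contains an arc $P_N\subset\Gamma_N$ that crosses the middle third of this slab and stays in it.

The arc $P_N$ is also part of a level line of $H_N'$. It is disjoint from $\Omega'_N$ and within distance $r$ of $\Gamma_N'$. As $E_N(c',r)$ fails for the primed system, $P_N\subset\Gamma_N'$.

Join $z$ to $P_N$ inside $\Omega_N'$. This path lies in $\Omega_N$, so it passes through the crosscut and then runs in $O_N$ over a distance of at least $c/6$. In the limit, that portion covers a subarc of $\Gamma$ which crosses a slab where $f=1$. This subarc lies in $\overline{\Omega'}$, and $\Omega'\subset\Omega$. It is therefore shared by $\Gamma$ and $\Gamma'$, with $\Omega$ and $\Omega'$ on the same side.

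The boundary values of $\phi$ there are $\pi$ for $\Omega$ and $\pi+\varepsilon$ for $\Omega'$. This contradicts Lemma 13. Hence $\Gamma_N\to\Gamma$ as curves, which proves Theorem 2.

For Theorem 3, we have shown that each CLE₄ loop is the limit of an outermost loop of the same sign. Conversely, consider outermost loops of $H_N$ of $d_*$-diameter at least $\varepsilon$. Any limit of them lies in the set $A$ of Theorem 1, and in a filled cluster by Lemma 15. So it lies on one of the finitely many CLE₄ loops of diameter at least $\varepsilon$. By Lemma 16, with probability tending to one, each such loop of $H_N$ is the one already matched to that CLE₄ loop. The last assertion of the theorem is Proposition 11. ∎

## 5 Proof of Lemma 7

By Girsanov's theorem (see [HW]), the law of $(x_1,\dots,x_N)$ on $[0,T]$, given $x(0)$, has density
$$\text{const}\cdot\mathsf V(x(T))\,1\{x_j<x_{j+1}\text{ on }[0,T]\text{ for all }j\},\qquad\mathsf V(x)=\prod_{j<k}\sin\frac{x_k-x_j}2,\tag{5.1}$$
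with respect to independent Brownian motions of variance $2/N$ per unit time. The same holds for $y$. In particular, meetings are never isolated, and two trajectories cross in every neighbourhood of a meeting.

(a) No three trajectories meet. By compactness there is a random $\varepsilon>0$ such that, in any subinterval of $[0,T]$ of length $\varepsilon$, each trajectory meets at most one other. So every end of an arc in $t>0$ is joined to exactly one other arc. Arcs shorter than $\varepsilon$ pair off into loops made of two arcs, and only finitely many others begin before $T$. The only arcs reaching $t=0$ are the two in Case B.

Thus the level lines are disjoint simple curves, and $H_N$ is constant along each side of each of them. The circular mean $\frac1{2\pi}\sum_j(y_j-x_j)$ of $H_N$ is a Brownian motion, while $H_N(t,\cdot)$ oscillates by at most $N$. Hence no line extends to $t=\infty$.

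The two sides of the formula for $H_N$ have the same jumps in $\theta$ at almost every time. They are locally constant off the trajectories and agree at $t=0$, so they are equal.

(b) We have $H_N\ge k+1$ on each open set $\{x_j<\theta<y_{j-k}\}$. A line of height $k+\frac12$ follows the boundaries of components of these sets. It passes between the indices $j$ and $j+1$ at a meeting of $y_{j-k}$ and $x_{j+1}$. These two paths cross there, so the two components overlap. The other side is symmetric.

(c) Consider $2N$ independent Brownian motions on the circle, and fix two of them and a rational time $q$. Exchanging the two paths after their first meeting following $q$ preserves the law, by the strong Markov property. Exchanging them after their last meeting before $q$ also preserves the law, by the symmetry of the excursions of their difference.

Select a loop lying before time $T$ by a rule that depends only on the curves. Reversing its sign amounts to exchanging two paths at each of its finitely many turning points. Every turning point is a meeting of one of the two kinds above.

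So sign reversal is an involution of the set of non-colliding configurations, and on each of countably many pieces it equals a measure-preserving bijection. It therefore preserves the restricted Wiener measure. It changes neither spectrum at time $T$, so it preserves the weights in (5.1) and the later evolution. This proves (c). ∎

## 6 Proof of Lemma 8 and Lemma 9

We first record some bounds for the stationary process $x$. They transfer to $y$. In Case A, $y$ has the same law as $x$. In Case B, $y$ interlaces at all times with the Case A solution driven by the same noise.

Write (1.1) forwards and backwards in time and subtract, as in [LZ]. The drifts cancel, which gives:
$$\text{an increment of }x_j\text{ is half the difference of increments of two Brownian motions of rate }2/N.\tag{6.1}$$
Next, for Haar measure one has $\mathbb Ee^{\operatorname{Tr}g(U)}\le\exp(N\hat g_0+\sum_{k\ge1}k|\hat g_k|^2)$ for smooth real $g$ [Si, Chapter 6]. Taking for $g$ a negative multiple of a bump function shows that an arc of length $l$ is empty with probability at most $e^{-cN^2l^2}$. Hence
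$$\frac1N\sum_{j=1}^N\mathbb E\exp\big(c'N^2(x_{j+1}(t)-x_j(t))^2\big)\le C.\tag{6.2}$$

**Proof of Lemma 8.** (a) The number of eigenvalues in an arc is a sum of independent Bernoulli variables with variance $O(\log N)$ [Me]. By Bernstein's inequality, with probability tending to one, all such counts are within $N^{1/10}$ of their means at all times in $N^{-2}\mathbb Z\cap[0,T]$. By (6.1), with probability tending to one, no particle moves more than $1/N$ between consecutive such times. Finally, $\sum_jx_j$ is a Brownian motion of rate $2$, which fixes the labelling.

(b) Let $\psi(t,\theta)=\pi(\max\{j:x_j(t)\le\theta\}-N\theta/2\pi)$. For smooth periodic $g$, Itô's formula gives
$$d\int\psi g\,d\theta=-\frac{\pi}{2N}\sum_{j,k}(g(x_j)-g(x_k))\cot\frac{x_j-x_k}2\,dt-\pi\sqrt{2/N}\sum_jg(x_j)\,dB_j,$$
with the diagonal terms defined by continuity. Insert $\sum_j\delta_{x_j}=N/2\pi+\partial_\theta\psi/\pi$. On $\mathcal R_T$ we have $|\psi|\le CN^{1/5}$, so the drift equals $-\int\psi\,\Lambda g\,d\theta+O(N^{-3/5})$.

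Now take $g=g_\rho$, which solves $(-\partial_t+\Lambda)g=\rho$. This gives
$$\langle\psi,\rho\rangle=\int\psi(0,\theta)g_\rho(0,\theta)\,d\theta-\sqrt\pi\,\xi(g_\rho)+\text{error}.$$
The error is $o(1)\|\rho\|_{C^6}$ in $L^2(\mathcal R_T)$, uniformly for $\rho$ supported in $\{t\le T\}$. Subtract the same identity for $y$, and use $\phi_N(0,\cdot)\to\pi1_I$, or $\phi_N(0,\cdot)=0$ in Case A. Summing over a localised Fourier basis gives (b).

(c) This is a homogenisation estimate in the spirit of [BEYY]. Let $v_j=\frac N2\partial_sy_j^{sf}$ for $s\in[0,1]$, and write $y$ for $y^{sf}$. Then $v(0)=0$ and
$$\dot v_j=-\sum_kc_{jk}(v_j-v_k)+u_j,\qquad c_{jk}=\frac1{2N\sin^2((y_j-y_k)/2)}.$$
The maximum principle gives $|v_j|\le t\|u\|_\infty$. The same bound holds for difference quotients in $s$, so we may integrate in $s$. It thus suffices to show, for each $s$, that $w_j=v_j-f(t,y_j)$ tends to zero uniformly, in probability. By the maximum principle again, we need only consider $t\le T$, where $f$ is supported before $T$.

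Put $\varepsilon=N^{-4/15}$, and stop when $\max_j|y_j-2\pi j/N|$ exceeds $2\varepsilon^3$. Write $f_j=f(t,y_j)$ and $f_j'=\partial_\theta f(t,y_j)$. The kernel
$$\frac{f(\theta)-f(\theta')-\partial_\theta f(\theta)\sin(\theta-\theta')}{2\sin^2((\theta-\theta')/2)}$$
is smooth, and its mean over $\theta'$ is $\Lambda f(\theta)$. Therefore $\sum_kc_{jk}(f_j-f_k)=f_j'b_j+\Lambda f(y_j)+O(\varepsilon^3)$, and
$$dw_j=\Big(-\sum_kc_{jk}(w_j-w_k)-2f_j'b_j+O(\varepsilon^3)\Big)dt-\sqrt{2/N}\,f_j'\,dB_j.$$

Consider the drift of $S=\sum_jw_j^4$. The first term contributes at most
$$-\sum_{j\ne k}c_{jk}(w_j-w_k)^2(w_j^2+w_k^2).\tag{6.3}$$
In $b_j$, the particles farther than $\varepsilon^2$ from $y_j$ contribute $O(\varepsilon)$, because the truncated cotangent is odd and has variation $O(\varepsilon^{-2})$. There are $O(N\varepsilon^2)$ nearer particles. After symmetrising in $j$ and $k$, each near pair contributes at most
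$$\frac CN\Big|\cot\frac{y_j-y_k}2\Big|\,|w_j-w_k|(w_j^2+w_k^2)+\frac CN(|w_j|^3+|w_k|^3).$$
The first part is absorbed by (6.3), at the cost of $C(w_j^2+w_k^2)/N$. Including the Itô term, the drift of $S$ is at most
$$C\sum_j(\varepsilon^2w_j^2+\varepsilon|w_j|^3)\le C(S+N\varepsilon^4).$$
So $e^{-Ct}(S+N\varepsilon^4)$, stopped, is a nonnegative supermartingale. It starts from $N\varepsilon^4=N^{-1/15}$. The maximal inequality and (a) finish the proof. ∎

**Proof of Lemma 9.** Choose a rectangle $(t_0,t_1)\times(\theta_0,\theta_1)$ containing $\operatorname{supp}f$, with closure in $B$. Call a piece of trajectory *inner* if $2\pi j/N\in(\theta_0,\theta_1)$ and $t\in(t_0,t_1)$. Let $\mathcal E$ be generated by all the other pieces.

By Lemma 8(a), there is an $\mathcal E$-measurable event of probability tending to one on which $Y_N$ is $\mathcal E$-measurable and $\langle\phi_N,\Delta f\rangle$ equals
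$$X_N=\pi\sum_{j\text{ inner}}\int_{t_0}^{t_1}\!\!\int_{x_j(t)}^{y_j(t)}\Delta f\,d\theta\,dt.$$
So it suffices to show that $G_N=\mathbb E(\Phi(X_N)\mid\mathcal E)$ has vanishing variance.

By (5.1), given $\mathcal E$, the inner pieces of each matrix are non-intersecting Brownian bridges between two walls. Their law is stochastically increasing in the walls and endpoints. This is the monotone coupling of [CH, Lemmas 2.6 and 2.7], which works equally with an upper wall.

Now $X_N$ is a difference of two increasing functions of the paths, each of which changes by at most $CN\varepsilon$ under a translation by $\varepsilon$. It follows that $G_N$ is $CN$-Lipschitz in the walls and endpoints, for the supremum norm.

Since $-\Delta=(-\partial_t+\Lambda)(\partial_t+\Lambda)$, formula (2.1) gives $X_N\to-\sqrt\pi M$, where $M=(\xi'-\xi)(u)$. Shift $\xi'$ by $su$ and $\xi$ by $-su$. By Lemma 8(c), applied to both matrices, the walls and endpoints move by $o(1/N)$. The Cameron–Martin formula then gives
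$$\mathbb E\big((G_N-\mathbb EG_N)e^{sM}\big)\to0\qquad(s\in\mathbb R).$$
The exponentials span a dense subspace of $L^2(\sigma(M))$. Hence
$$\operatorname{Var}G_N=\mathbb E\big((G_N-\mathbb EG_N)\Phi(X_N)\big)\to0.\qquad∎$$

## 7 Proof of Lemma 10

If the field fluctuated near $A_N$, there would be two configurations with the same $A_N$ whose difference is large there. We show that they can be chosen so that their difference has bounded energy in both directions and vanishes on $A_N$. A Poincaré inequality then gives a contradiction.

Convexity across trajectories is obtained by integrating out some coordinates. Related uses of decimation and of log-concavity for lattice surfaces appear in [CD, MP].

### 7.1 The conditional law

In Case B let $O$ be the complement of $\gamma_N$. In Case A let $O$ be the union of the interiors of the loops of generation $k$ that enclose area at least $a_N$ in $\mathbb D$. We take $a_N>0$ so small that the remaining loops contribute $o(1)\|\rho_N\|_\infty$ to the pairing, in probability.

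Let $\mathcal F$ be generated by $O$ and the labelled trajectories outside $O$. It determines $A_N$ and $m_N$. By Lemma 7(c), the conditional law of
$$X=\langle\phi_N-m_N,\rho_N1_O\rangle$$
given $\mathcal F$ is symmetric. Fix $T_N$ so large that $\partial O$ lies before time $T_N$ with probability tending to one, and work on that event.

**Lemma 17.** *Given $\mathcal F$, the pieces of trajectories in $O\cap\{t\le T_N\}$ have law*
$$\mathrm{const}\cdot1_{\mathcal K}\,\mathsf V(x(T_N))\mathsf V(y(T_N))\,d\mathsf G.$$
*Here $\mathsf G$ is the law of independent Brownian bridges between the given endpoints, or Brownian motions for pieces reaching $T_N$. The set $\mathcal K$ consists of the ordered configurations that stay in $O$, and it is convex.*

**Proof.** At positive times, trajectories enter and leave $O$ only at the finitely many turning points of $\partial O$. Each of these is the first meeting of a specified pair after a rational time, or its last meeting before one. The rational time can be chosen so that both paths lie on $\partial O$ in between.

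Fix one of the countably many choices of these data. For independent Brownian motions, apply the strong Markov property forwards at first meetings and backwards at last meetings. It shows that the remaining pieces have conditional law $\mathsf G$. The event that the configuration is non-colliding and that these data are the true ones is the intersection of $\mathcal K$ with a condition on the other pieces. The formula now follows from (5.1).

For convexity, work in the universal cover. Consider two admissible versions of one piece, closed by a horizontal segment if they reach $T_N$. The complement of $O$ is connected to $\{t=0\}$, and near a turning point at the end of the piece it lies on the opposite side in time. So it cannot enter the region between the two versions. Their convex combinations therefore stay in $O$. ∎

Note that $\mathsf V$ is log-concave. We use the Prékopa–Leindler inequality in the following form, compare [FÜ].

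**Lemma 18.** *Let $\mu=e^{-W}\mathsf G$ be a probability measure, where $\mathsf G$ is Gaussian with Cameron–Martin norm $\|\cdot\|$. If $\mu(S_\pm)\ge\varepsilon$, then there are $\omega^\pm\in S_\pm$, with $W(\omega^\pm)$ finite, such that*
$$\tfrac18\|\omega^+-\omega^-\|^2+\tfrac12W(\omega^+)+\tfrac12W(\omega^-)-W\big(\tfrac{\omega^++\omega^-}2\big)\le1+\log(1/\varepsilon).$$

**Proof.** Suppose the left side is always at least $D$. Apply the Prékopa–Leindler inequality in the first $n$ Gaussian coordinates, with the others fixed, and let $n\to\infty$. Backward martingale convergence gives $e^{-D}\ge\sqrt{\mu(S_+)\mu(S_-)}$. ∎

### 7.2 Convexity across trajectories

We describe the construction for $x$. It is carried out for $y$ at the same time.

Divide time into windows of length $\tau/N$, where $\tau$ is a large constant, and take $T_N$ to be the end of a window. Group the windows into blocks of three. A *site* $(j,n)$ is an index together with a block. Using a proper three-colouring of $\mathbb Z/N\mathbb Z$, assign to each site one window of its block, so that neighbouring indices receive different windows.

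For a site $c=(j,n)$, let $e_c$ be the tent function on its window with height $\sigma=\sqrt{\tau/2}/N$. It has Cameron–Martin norm one. Let $t_c$ be the midpoint of the window and $t_c^\pm$ its ends, and set
$$s_c=\frac{x_j(t_c)-\frac12x_j(t_c^-)-\frac12x_j(t_c^+)}{\sigma},\qquad g_c=\frac{x_{j+1}(t_c)-x_{j-1}(t_c)}\sigma,$$
$$\kappa_c=\exp\big(\varepsilon_0s_c^2+(2+\varepsilon_0^{-1})g_c^2\big).$$
By (6.1) and (6.2), we can fix first $\varepsilon_0$ small and then $\tau$ large so that, for every block,
$$N^{-1}\textstyle\sum_j\mathbb E\kappa_{(j,n)}^8\le C.\tag{7.1}$$
This also holds for $y$ in Case B. There, interlacing changes $s_c$ and $g_c$ by at most a bounded number of stationary gaps divided by $\sigma$.

Call $c$ *free* if $x_j$ lies in $O$ throughout its window. Write the configuration in Lemma 17 as $\tilde\omega+\sum_{c\text{ free}}s_ce_c$. Under $\mathsf G$, the $s_c$ are standard Gaussians, independent of each other and of $\tilde\omega$.

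Given $\tilde\omega$, the constraint $\mathcal K$ confines each $s_c$ separately to an interval $(a_c,b_c)$ of length at most $g_c$. Explicitly,
$$b_c-s_c=\inf_t\frac{\min\{x_{j+1}(t),r(t)\}-x_j(t)}{e_c(t)},\tag{7.2}$$
where $r(t)\le\infty$ is the first point outside $O$ to the right of $x_j(t)$. The function $r$ is the same for all configurations in $\mathcal K$. There is a symmetric formula for $a_c$. As functions of $\tilde\omega$, $b_c$ is concave and $a_c$ is convex.

Thus $\tilde\omega$ has density $e^{-W}$ with respect to a Gaussian measure, where
$$W=W_0+\sum_{c\text{ free}}\Theta(a_c,b_c),\qquad\Theta(a,b)=-\log\int_a^be^{-s^2/2}ds,$$
and $W_0$ is convex.

Let $p$ be the density of a standard Gaussian conditioned on $(a,b)$, and let $\bar s=p(a)-p(b)$ be its mean. Differentiating twice gives
$$\operatorname{Hess}\Theta[(\alpha,\beta)]=p(a)p(b)(\alpha-\beta)^2+p(a)(\bar s-a)\alpha^2+p(b)(b-\bar s)\beta^2 .$$
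With $K=\exp((b-a)\max(|a|,|b|))$ we have $p\ge1/(K(b-a))$. So $\bar s-a$ and $b-\bar s$ are at least $(b-a)/2K$, and
$$\operatorname{Hess}\Theta\ge(2K^2)^{-1}\,\mathrm{Id}.\tag{7.3}$$
Along the segment between the values of $(a_c,b_c)$ in two configurations $\omega^\pm$, we have $K^2\le\kappa_c^+\kappa_c^-$.

Finally, write $s_c=q(a_c,b_c,\zeta_c)$, where $q(a,b,\cdot)$ is the increasing map taking the standard Gaussian to $p$. The $\zeta_c$ are standard Gaussians, independent of each other and of $\tilde\omega$. The map $q$ is $1$-Lipschitz in each variable. To see this, let $F$ be the Gaussian distribution function, differentiate $F(q)=(1-F(\zeta))F(a)+F(\zeta)F(b)$, and use the concavity of $F'\circ F^{-1}$.

### 7.3 The energy estimate

Call a configuration *good* if it lies in $\mathcal R_{T+\ell+20}$ and $\sum\kappa_c^8\le C_1N^2$. The sum runs over the sites of both matrices with times in $[T-20,T+\ell+20]$. By (7.1), we can choose $C_1=C_1(\varepsilon,\ell)$ so that for large $N$,
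$$\mathbb P(\text{not good}\mid\mathcal F)\le\varepsilon/8$$
holds with probability at least $1-\varepsilon/2$. Condition on such an outcome of $\mathcal F$. Constants may now depend on $\varepsilon$ and $\ell$.

Suppose that $\mathbb P(X>d\mid\mathcal F)\ge\varepsilon/4$ for some $d\geq 0$. It suffices to show that $d\le C\delta\|\rho_N\|_\delta$.

By symmetry, the sets $S_\pm=\{\pm X>d\}\cap\{\text{good}\}$ both have conditional probability at least $\varepsilon/8$. Apply Lemma 18 in the variables $(\tilde\omega,\zeta)$, and write $[Z]=Z(\omega^+)-Z(\omega^-)$. The function $\Theta$ increases in $a$ and decreases in $b$. So (7.3), together with the convexity of $W_0$, $a_c$ and $-b_c$, gives
$$\|[\tilde\omega]\|^2+\sum_c[\zeta_c]^2+\sum_c\frac{[a_c]^2+[b_c]^2}{\kappa_c^+\kappa_c^-}\le C.\tag{7.4}$$

Put $w_j=N[x_j]$. For $c=(j,n)$, let $z_c$ be the supremum of $|w_j|$ on block $n$, and define
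$$\epsilon_c=\operatorname{osc}_{\text{block }n}w_j+N\sigma\big(|[a_c]|+|[b_c]|+|[s_c]|\big),$$
omitting the second term if $c$ is not free. The Cameron–Martin norm squared is $\frac N2\sum\int\dot\omega^2dt$, and $|[s_c]|\le|[a_c]|+|[b_c]|+|[\zeta_c]|$. Hence (7.4) and the Cauchy–Schwarz inequality give
$$\sum_c\epsilon_c^2/(\kappa_c^+\kappa_c^-)\le C.\tag{7.5}$$

We claim that for each of the neighbours $c'=(j\pm1,n)$ and $c'=(j,n\pm1)$ of $c$,
$$z_c\le z_{c'}+\epsilon_c.\tag{7.6}$$
For $c'=(j,n\pm1)$ this is clear. If $c$ is not free, then $w_j$ vanishes somewhere in the block, so $z_c\le\epsilon_c$.

Now let $c$ be free. The minimum in (7.2) differs between the two configurations by at most $z_{(j+1,n)}/N$. If $|w_j|\ge z_{(j+1,n)}+v$ throughout the window, with $v>0$, then $w_j$ has constant sign there. Since $e_c\le\sigma$, (7.2) gives $|[b_c-s_c]|\ge v/(N\sigma)$. This proves (7.6) for $j+1$, and $a_c$ gives it for $j-1$.

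Call $c$ *anchored* if $z_c\le\epsilon_c$. Sites that are not free are anchored. By the argument just given, so is a free site for which $r(t)<x_{j+1}(t)$ throughout its window.

Let $Q$ be a square of side about $\delta$, from a grid, that meets $\operatorname{supp}\rho_N$. Let $\hat Q$ be the rectangle of sites whose positions $(t,2\pi j/N)$ are within $10\delta$ of $Q$ in each coordinate. It has of order $N\delta$ rows and columns. The complement of $O$, together with $\{t=0\}$, is path-connected and contains $A_N$. So it contains a path of diameter at least $\delta$ within distance $7\delta$ of $Q$. There are two cases.

* The path has width at least $\delta/2$ in $\theta$. By rigidity it then crosses at least $cN\delta$ of the trajectories $x_j$. Each crossing is at a point outside $O$, where $w_j=0$. So at least $cN\delta$ columns of $\hat Q$ contain an anchored site.
* The path has extent at least $\delta/2$ in time. In each block it traverses, it either meets some $x_j$, or stays between $x_j$ and $x_{j+1}$ for a single $j$. In both situations $(j,n)$ is anchored. So at least $cN\delta$ rows of $\hat Q$ contain an anchored site.

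Sum (7.6) along these columns or rows, then in the other direction, and average over them. This gives
$$\sum_{c\in\hat Q}z_c\le CN\delta\sum_{c\in\hat Q}\epsilon_c .$$

Moving $x_j(t)$ changes $\phi_N(t,\cdot)$ by $\pm\pi$ on the interval it sweeps. Including the sites of both matrices, we obtain
$$2d\le[X]\le\frac C{N^2}\sum_Q\sup_Q|\rho_N|\sum_{c\in\hat Q}z_c\le\frac{C\delta}N\sum_Q\sup_Q|\rho_N|\sum_{c\in\hat Q}\epsilon_c .$$
The rectangles $\hat Q$ have bounded overlap. By Hölder's inequality with exponents $\frac83,8,2$, the last expression is at most
$$\frac{C\delta}N\cdot N^{3/4}\|\rho_N\|_\delta\cdot\Big(\sum_c(\kappa_c^+\kappa_c^-)^4\Big)^{1/8}\Big(\sum_c\frac{\epsilon_c^2}{\kappa_c^+\kappa_c^-}\Big)^{1/2},$$
where $c$ runs over the union of the $\hat Q$. Both configurations are good, so the first sum is at most $C_1N^2$. The second is bounded by (7.5). Hence $d\le C\delta\|\rho_N\|_\delta$, which proves Lemma 10. ∎
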